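\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\K{\mathbb K}
\def\O{\mathcal O}
\def\V{\mathcal V}
\def\E{\mathcal E}
\def\T{\mathcal T}
\def\q{\mathsf q}
\def\g{\mathsf g}
\def\sd{\mathsf d}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Sym}{\mathrm{Sym}^{\bullet}}
\newcommand{\Lam}{\Lambda^{\bullet}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[K-theoretic DT theory and Jacobi forms]{K-theoretic Donaldson-Thomas theory and Jacobi forms for exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The refined curve counts of an elliptic Calabi-Yau threefold are expected to be Fourier coefficients of Jacobi forms. We prove this, in every degree, for the six threefolds that engineer the minimal six-dimensional superconformal theories with gauge groups $SU(3)$, $SO(8)$, $F_4$, $E_6$, $E_7$ and $E_8$. We obtain the conjectured weight, index and denominator, and a recursion that determines the Jacobi forms.

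The main step is a form of geometric engineering that does not require the threefold to be toric. If a Calabi-Yau threefold with a torus action contains a suitable Hirzebruch surface, then its K-theoretic partition function is a series of Euler characteristics of tautological classes on the moduli spaces of rank two instantons. We reduce this statement by degeneration to a family of toric threefolds, where it follows from the limit under a preferred slope.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Refined curve counts on elliptic threefolds}
Let $X$ be a smooth Calabi-Yau threefold with the action of a torus that scales $\mathcal K_X^\vee$ by a nontrivial weight $\kappa$. Nekrasov and Okounkov \cite{NO} attach to $X$ the K-theoretic partition function
$$Z(X)=\sum_{\beta,j}Q^ju^\beta\,\chi\big(PT(X,\beta,j),\tilde\O^{\vir}\big),$$
where $PT(X,\beta,j)$ is the moduli space of stable pairs. This series is a mathematical definition of the refined topological string. For many toric $X$, it can be computed from the refined topological vertex and matched with a partition function of gauge theory; see \cite{IKV,NO,Ar}. Our aim is to treat threefolds that are not toric. We use the variables
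\begin{equation}\label{tvars}
t_1=-Q\kappa^{-1/2},\qquad t_2=-Q^{-1}\kappa^{-1/2},\qquad \hbar=t_1t_2,\qquad P=(1-t_1^{-1})(1-t_2^{-1}).
\end{equation}

\subsubsection{Six threefolds}
Let $C$ be the zero section of the surface $\mathrm{Tot}\,\O_{\P^1}(-n)$. For each $n$ in the following table, there is an elliptic Calabi-Yau threefold $X_n$ over this surface whose fibers along $C$ are described by the affine Dynkin diagram of a root system $\Delta$. Equations are given in Section \ref{six}.
$$\begin{array}{c|cccccc}
n&3&4&5&6&8&12\\ \hline
\Delta&A_2&D_4&F_4&E_6&E_7&E_8
\end{array}$$
The dual Coxeter number is $h^\vee=3(n-2)$. We normalize long roots by $(\alpha,\alpha)=2$ and set $d_\alpha=2/(\alpha,\alpha)$.

The preimage of $C$ is a union of ruled surfaces $S_0,\dots,S_p$. The rulings of $S_1,\dots,S_p$ are the simple roots of $\Delta$. The \emph{degree} of a curve is its degree over $C$. Let $\delta$ be the class of an elliptic fiber. In the rational span of the curves on $S_1,\dots,S_p$, there is a unique class $\beta_0$ of degree one orthogonal to $S_1,\dots,S_p$. With $e(\xi)=\exp(2\pi i\xi)$, write
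$$u^\delta=\q=e(\tau),\quad u^\alpha=e((\alpha,a)),\quad \kappa^{-1/2}=e\big(\tfrac{\epsilon_1+\epsilon_2}2\big),\quad -Q=e\big(\tfrac{\epsilon_1-\epsilon_2}2\big).$$
Here $a$ lies in the Cartan subalgebra, and $t_i=e(\epsilon_i)$.

\begin{definition}\label{Zkdef}
Let $Z_{\rm fib}$ be the degree zero part of $Z(X_n)$. Define series $Z_k(\tau,a,\epsilon_1,\epsilon_2)$ by
$$\frac{Z(X_n)}{Z_{\rm fib}}=\sum_{k\ge0}u^{k\beta_0}\prod_{j\ge1}(1-\q^j)^{-4h^\vee k}\cdot Z_k .$$
\end{definition}

\subsubsection{Modularity}
Set
$$\vartheta(\xi)=\big(e(\xi/2)-e(-\xi/2)\big)\prod_{j\ge1}\frac{(1-\q^je(\xi))(1-\q^je(-\xi))}{(1-\q^j)^2}$$
and
$$\mathsf D_k=\prod_{j=1}^k\vartheta(j\epsilon_1)\vartheta(j\epsilon_2)\prod_{\alpha\in\Delta}\ \prod_{\substack{r,s\ge1\\ d_\alpha rs\le k}}\vartheta\big(r\epsilon_1+s\epsilon_2-(\alpha,a)\big).$$

\begin{theorem}\label{jacobi}
For each of the six threefolds and each $k\ge0$, the series $\mathsf D_kZ_k$ is the Fourier expansion of a Weyl invariant weak Jacobi form in $(\tau,a,\epsilon_1,\epsilon_2)$. The meromorphic Jacobi form $Z_k$ has weight $2h^\vee k$ and index $\mathfrak m_k/2$, where
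$$\mathfrak m_k=-nk\,(a,a)+nk^2\epsilon_1\epsilon_2-(n-2)k\,(\epsilon_1^2+3\epsilon_1\epsilon_2+\epsilon_2^2).$$
\end{theorem}

In particular, $\eta(\tau)^{-4h^\vee k}Z_k$ has weight zero. In physics, this function is the elliptic genus of $k$ instanton strings.

\subsubsection{Recursion}
We also compute the residues of $Z_k$. Fix $\alpha\in\Delta$ and $r,s\ge1$, restrict to the hyperplane
\begin{equation}\label{hyper}
(\alpha,a)=r\epsilon_1+s\epsilon_2,
\end{equation}
and set
\begin{equation}\label{Udef}
l=d_\alpha rs,\qquad a'=a-s\epsilon_2\alpha^\vee,\qquad U=\frac1P\sum_{\gamma\in\Delta}\Big(e((\gamma,a))-e((\gamma,a'))\Big).
\end{equation}
We will see that $U=\sum_we(w)$ for a collection of $2h^\vee l$ linear forms $w$, exactly one of which is zero.

\begin{theorem}\label{recursion}
For $l\le k$, on the hyperplane \eqref{hyper} we have
\begin{equation}\label{ellres}
\vartheta\big(r\epsilon_1+s\epsilon_2-(\alpha,a)\big)\,Z_k(a)=\frac{Z_{k-l}(a')}{\prod_{w\ne0}\vartheta(w)} .
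\end{equation}
Starting from $Z_0=1$, these equations determine $Z_k$ among all functions with the denominator and the index in $a$ given in Theorem \ref{jacobi}.
\end{theorem}

We compute $Z_{\rm fib}$ in Proposition \ref{degzero} up to a factor that involves only the multiples of $\delta$. So $Z(X_n)$ is determined up to this factor.

\subsubsection{Earlier work}
Huang, Katz and Klemm \cite{HKK} conjectured that unrefined partition functions of elliptic threefolds are ratios of weak Jacobi forms. Oberdieck and Shen \cite{OS} studied the elliptic transformation law of the unrefined series by wall-crossing. The threefolds $X_n$ were investigated in \cite{HKLV}. Theorem \ref{jacobi} is the modular ansatz for their refined partition functions proposed by Del Zotto and Lockhart \cite{DL} and by Del Zotto, Gu, Huang, Kashani-Poor, Klemm and Lockhart \cite{DGHKKL}. The denominator $\mathsf D_k$ is the one proposed by Kim, Lee and Park \cite[Sec.~2.2]{KLP}. These papers assume the ansatz and use it to compute in low degree. A different conjectural recursion for $Z_k$ comes from the blowup equations of \cite{GKSW}; we neither use nor prove those equations.

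\subsection{Geometric engineering}
Katz, Klemm and Vafa \cite{KKV} observed that a ruled surface in a Calabi-Yau threefold gives rise to an $SU(2)$ gauge theory. We deduce Theorems \ref{jacobi} and \ref{recursion} from a general form of this principle.

\subsubsection{Threefolds containing a Hirzebruch surface}
Throughout, we assume that $X$ has an equivariant projective map to an affine variety with finitely many torus fixed points. Let $S\subset X$ be an invariant Hirzebruch surface with ruling $f$ and a section $B$, and set $m=B^2$. We write
\begin{equation}\label{xv}
u^\beta=x^{-\beta\cdot S}\,v^{\bar\beta},\qquad z=v^{\bar B},
\end{equation}
where $\bar\beta$ is the class of $\beta$ modulo $\Z f$. Thus $u^f=x^2$.

Let $M(2,k)$ be the moduli space of rank two torsion free sheaves on $\P^2$ with $c_2=k$, framed at infinity. Let $t_1,t_2$ scale $\C^2$, and give the framing the weights $x^{\pm1}$. Let $\V$ be the rank $k$ tautological bundle, and let $\E$ be the K-theory class of the fiber of the universal sheaf at the origin. A \emph{descendent} is a polynomial $\g$ in the Adams operations of $\E$ and $\E^\vee$. Set
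\begin{equation}\label{corr}
\langle\g\rangle=\sum_{k\ge0}\big(z\hbar^{-1}(-\hbar^{-1/2})^m\big)^k\,\chi\big(M(2,k),(\det\V)^m\otimes\g\big),
\end{equation}
expanded around $x=0$, and set
$$Z_f=\Sym\Big(-\frac{(1+\hbar^{-1})\,u^f}{P}\Big).$$

\begin{theorem}\label{engineering}
Suppose that some nef divisor on $X$ is zero on $f$ and positive on $B$. Then there is a series $\g$ in the variables $v$, whose coefficients are polynomials in $\E$, such that
$$Z(X)=Z_f\cdot\langle\g\rangle .$$
\end{theorem}

The series $\g$ records the geometry of $X$ away from $S$, and we give no formula for it. What matters is that it does not involve $x$. All series $\langle\g\rangle$ have the same analytic structure in $x$, which gives the following.

\begin{corollary}\label{weyl}
The coefficient of each monomial in $v$ in $Z(X)/Z_f$ is a rational function of $x$, invariant under $x\mapsto x^{-1}$. Away from $0$ and $\infty$, it has only simple poles, located at $x^{\pm2}=t_1^rt_2^s$ with $r,s\ge1$. Its residues satisfy the recursion \eqref{zam}.
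\end{corollary}

For unrefined invariants of projective threefolds, rationality and invariance are due to Buelles and Moreira \cite{BM}. For particular toric threefolds, explicit identities of the form in Theorem \ref{engineering} can be found in \cite{IKV,Ta,Ar,HS}. The recursion \eqref{zam} is a K-theoretic form of Zamolodchikov's recursion \cite{Z}. For Nekrasov functions with standard matter, such recursions appear in \cite{Po,FL,Y,SB}.

\subsubsection{Reduction to toric threefolds}
Degeneration to the normal cone of $S$ writes $Z(X)$ as a combination of series that depend only on $S$, with coefficients independent of $x$. We do not compute these series. Instead, we embed $S$ in a family of toric threefolds whose moduli spaces of stable pairs are proper. Their partition functions equal their limits under a preferred slope, and Arbesfeld's vertex formula \cite{Ar} identifies these limits with instanton sums. The family is large enough to recover all of the series attached to $S$.

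\subsubsection{Affine Weyl symmetry}
We then apply Corollary \ref{weyl} to each $S_i\subset X_n$. The resulting reflections generate the affine Weyl group, so $\mathsf D_kZ_k$ is a theta function of $a$. The index of $Z_k$ in $a$ is negative, so $Z_k$ is determined by its residues. The equations for the residues are modular, and hence so is their solution.

\subsection{Outline}
In Section \ref{prelim} we define the invariants and record a degeneration formula. In Section \ref{instanton} we describe the poles of the series $\langle\g\rangle$. In Section \ref{limits} we compute preferred limits of toric partition functions. We prove Theorem \ref{engineering} and Corollary \ref{weyl} in Section \ref{hirzebruch}, and Theorems \ref{jacobi} and \ref{recursion} in Section \ref{elliptic}.

\subsection{Notation}
We set $\hbar^{1/2}=\kappa^{-1/2}$ and
$$A=\Z[Q^{\pm1},\kappa^{\pm1/2}],\qquad \varpi=\hbar^{1/2}P=Q+Q^{-1}+\kappa^{1/2}+\kappa^{-1/2}.$$
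The Adams operation $\psi^j$ raises $-Q$, $x$, $u^\beta$, $v^{\bar\beta}$ and all torus weights to the $j$th power, and $\Sym F=\exp\sum_{j\ge1}\psi^j(F)/j$. For a character $U=\sum w$, set
$$\Lam U=\prod(1-w),\qquad \hat a(U)=\prod\frac1{w^{1/2}-w^{-1/2}},\qquad \sd(U)=\prod(-\hbar^{-1/2}w).$$
Checking one weight at a time gives
\begin{equation}\label{flip}
\frac1{\Lam(U+\hbar^{-1}U)}=\frac{\hat a(U+\hbar U^\vee)}{\sd(U)} .
\end{equation}
Our conventions for partitions are those of \cite{Ar}. In particular, $\|\lambda\|^2=\sum\lambda_i^2$, and a box $(b_1,b_2)$ lies in row $b_1+1$. We set
$$V_\lambda=\sum_{(b_1,b_2)\in\lambda}t_1^{-b_1}t_2^{-b_2},\qquad I_\lambda=1-PV_\lambda,\qquad T_\lambda=\frac{1-I_\lambda^\vee I_\lambda}P,\qquad D_\lambda=\sd(V_\lambda).$$

Let $\mathfrak m$ be an integral symmetric bilinear form on a lattice, and write $\mathfrak m(\xi)=\mathfrak m(\xi,\xi)$. A \emph{Jacobi form} of weight $\mathsf w$ and index $\mathfrak m/2$ is a function $\phi(\tau,\xi)$ that is invariant under $\tau\mapsto\tau+1$ and satisfies
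\begin{align*}
\phi(-1/\tau,\xi/\tau)&=\tau^{\mathsf w}\,e\big(\mathfrak m(\xi)/2\tau\big)\,\phi(\tau,\xi),\\
\phi(\tau,\xi+\lambda\tau+\mu)&=(-1)^{\mathfrak m(\lambda+\mu)}\,e\big(-\mathfrak m(\lambda)\tau/2-\mathfrak m(\lambda,\xi)\big)\,\phi(\tau,\xi)
\end{align*}
for $\lambda,\mu$ in the lattice. It is \emph{weak} if it is holomorphic and involves no negative powers of $\q$. For example, $\vartheta$ is weak of weight $-1$ and index $\xi^2/2$. The lattice in Theorem \ref{jacobi} is the sum of the coroot lattice and $\Z^2$.

\section{K-theoretic stable pair invariants}\label{prelim}

\subsection{The partition function}
Let $\mathbb T$ be the torus acting on $X$. Curve classes are taken up to numerical equivalence. By our standing assumption, the $\mathbb T$-fixed locus of $PT(X,\beta,j)$ is proper. The virtual tangent space at a pair $\mathbb I$ is $\T^{\vir}=-R\mathrm{Hom}(\mathbb I,\mathbb I)_0$, and $\tilde\O^{\vir}=\O^{\vir}\otimes(\det\T^{\vir})^{-1/2}$. By localization and virtual Riemann-Roch \cite{FG},
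\begin{equation}\label{RR}
\chi\big(PT(X,\beta,j),\tilde\O^{\vir}\big)=\int_{[PT(X,\beta,j)]^{\vir}}\hat A(\T^{\vir}).
\end{equation}
The right side lies in the field $\Bbbk$ of formal sums $\sum_{i\ge i_0}F_i$, where $F_i$ is a homogeneous rational function of degree $i$ on $\mathrm{Lie}\,\mathbb T$. We set $\K=\Bbbk((Q))$. The coefficients of $Z(X)$, and those of the polynomials in Theorem \ref{engineering}, lie in $\K$. As $\kappa$ is nontrivial, $A$ is a subring of $\K$.

\subsection{Degeneration}
Let $S\subset X$ be an invariant Hirzebruch surface. Degeneration to the normal cone breaks $X$ into $X\cup_SY$, where $Y=\P(N_{S/X}\oplus\O)$ is attached along its section at infinity. The moduli spaces of relative stable pairs on $X/S$ and $Y/S$ have evaluation maps $\mathrm{ev}$ to the Hilbert schemes $S^{[d]}$. Set
\begin{align*}
\mathsf X_\beta&=\sum_jQ^j\,\mathrm{ev}_*\big(\hat A(\T^{\vir})\cap[PT(X/S,\beta,j)]^{\vir}\big),\\
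\mathsf Y_d&=\sum_{j,\gamma}Q^ju^\gamma\,\mathrm{ev}_*\big(\hat A(\T^{\vir})\cap[PT(Y/S,(\gamma,d),j)]^{\vir}\big).
\end{align*}
Here $(\gamma,d)$ is the class on $Y$ that projects to $\gamma\in H_2(S)$ and meets the relative divisor $d$ times. The class $\T^{\vir}=-R\mathrm{Hom}(\mathbb I,\mathbb I)_0$ is computed on the expanded threefold. Note that $\mathsf X_\beta=0$ unless $\beta$ is effective and $\beta\cdot S\ge0$. We count $0$ as an effective class.

\begin{proposition}\label{degen}
We have
$$Z(X)=\sum_\beta u^\beta\,(\mathsf X_\beta,\mathsf Y_{\beta\cdot S}),\qquad\text{where}\quad(\xi,\xi')=Q^{-d}\int_{S^{[d]}}\frac{\xi\,\xi'}{\hat A(\T S^{[d]})}.$$
\end{proposition}
\begin{proof}
We use the degeneration formula for virtual classes of \cite{LW} and \cite[Sec.~3]{MPT}. It states that the virtual class of $PT(X)$ specializes to the sum of the classes of the fiber products
$$PT(X/S,\beta,j_1)\times_{S^{[d]}}PT(Y/S,(\gamma,d),j_2),$$
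whose pairs have class $\beta+\gamma$ and Euler characteristic $j_1+j_2-d$. The fixed loci are proper over the base of the degeneration, so the formula applies to equivariant integrals.

The complex $R\mathrm{Hom}(\mathbb I,\mathbb I)_0$ is perfect over the whole family. On a fiber product, the normalization sequence shows that $\T^{\vir}$ is the sum of the classes $\T^{\vir}$ of the two factors, minus $\T S^{[d]}$. As $\hat A$ is multiplicative, the claim follows from \eqref{RR}.
\end{proof}

\section{Poles of instanton sums}\label{instanton}

\subsection{Localization}
We refer to \cite{NY} for the basic properties of $M(2,k)$. With $W=x+x^{-1}$, the class $\E$ and the tangent bundle $\T$ satisfy
\begin{equation}\label{tangent}
\E=W-P\V,\qquad P\,\T=W^\vee W-\E^\vee\E .
\end{equation}
The fixed points are pairs of partitions $(\lambda,\mu)$ of total size $k$. At such a point,
$$\V=xV_\lambda+x^{-1}V_\mu,\qquad \E=xI_\lambda+x^{-1}I_\mu,\qquad \T=T_\lambda+T_\mu+N+\hbar N^\vee,$$
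where $N=x^2(1-I_\lambda I_\mu^\vee)/P$. We have $\sd(N)=x^{2k}D_\lambda/D_\mu$ and $\det\T=\hbar^{2k}$. So localization and \eqref{flip} give
\begin{multline}\label{fixedsum}
\langle\g\rangle=\sum_{\lambda,\mu}(zx^{2+m})^{|\lambda|}(zx^{2-m})^{|\mu|}\,\hat a(T_\lambda)D_\lambda^{m+1}\,\hat a(T_\mu)D_\mu^{m-1}\\
\cdot\Sym\Big(\frac{(1+\hbar^{-1})\,x^2(1-I_\lambda I_\mu^\vee)}P\Big)\,\g(xI_\lambda+x^{-1}I_\mu).
\end{multline}

\subsection{Admissible series}
For $r,s\ge1$, set
$$V_{r,s}=\sum_{i=0}^{r-1}\sum_{j=0}^{s-1}t_1^{-i}t_2^{-j},\qquad T_{r,s}=\sum_{i=1-r}^r\sum_{j=1-s}^st_1^it_2^j .$$
Then $\det T_{r,s}=\hbar^{2rs}$. If $x^2=t_1^rt_2^s$ and $x'=xt_2^{-s}$, then $\sd(xV_{r,s})^2=1$ and
\begin{equation}\label{rect}
x+x^{-1}-x'-x'^{-1}=P\,xV_{r,s},\qquad x^2+x^{-2}-x'^2-x'^{-2}=P\,T_{r,s}.
\end{equation}

\begin{definition}\label{adm}
A series $H=\sum_kH_k(x)z^k\in\K((x))((z))$ is \emph{admissible} if the following hold for every $k$.
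\begin{enumerate}
\item $H_k$ is the expansion of a rational function with $H_k(x^{-1})=H_k(x)$.
\item Away from $0$ and $\infty$, its poles are simple and lie at $x^{\pm2}=t_1^rt_2^s$ with $r,s\ge1$.
\item For all $r,s\ge1$, at both points where $x^2=t_1^rt_2^s$ we have
\begin{equation}\label{zam}
(1-x^{-2}t_1^rt_2^s)\,H_k(x)=\sd(xV_{r,s})^m\,\frac{\hbar^{rs}}{\Lam(T_{r,s}-1)}\,H_{k-rs}(xt_2^{-s}).
\end{equation}
\end{enumerate}
A series involving further variables is admissible if its coefficients with respect to these variables are admissible.
\end{definition}

Only the parity of $m$ matters. Admissible series form a vector space over $\K((z))$, closed under $z$-adically convergent sums.

\begin{proposition}\label{poles}
For every descendent $\g$, the series $\langle\g\rangle$ is admissible.
\end{proposition}
\begin{proof}
Exchanging the two framing vectors gives (1). Write $M=M(2,k)$ and $\mathcal F=\hbar^{-k}\sd(\V)^m\g$. By localization, the poles of $\chi(M,\mathcal F)$ in $x$ lie on the divisors $y=1$, where $y=x^{-2}t_1^rt_2^s$ and $(r,s)\in\Z^2$.

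After splitting $\g$ by parity and multiplying by a power of $x$, we may work with the torus $\mathsf T$ with coordinates $t_1,t_2,x^2$. Let $M'$ be the fixed locus of the subtorus $\mathsf T'=\ker y$, and let $\mathcal N$ be its normal bundle. The class $\Lam\mathcal N^\vee$ is invertible near the generic point of $\mathsf T'$, and
\begin{equation}\label{partial}
\chi(M,\mathcal F)=\chi(M',\mathcal F/\Lam\mathcal N^\vee).
\end{equation}

We describe $M'$ using ADHM data $(B_1,B_2,\imath,\jmath)$ with $[B_1,B_2]+\imath\jmath=0$. The space $M$ is proper over the affine Uhlenbeck space, whose points are pairs consisting of a framed bundle and a zero-cycle on $\C^2$. Functions on the Uhlenbeck space are generated by the traces of words $b$ in $B_1,B_2$ and by the entries of the matrices $\jmath b\imath$. Generators of nontrivial $\mathsf T'$-weight vanish on $M'$. If $r$ and $s$ are not both positive or both negative, this covers all nonconstant generators. Then $M'$ is proper and \eqref{partial} has no pole. By (1), it remains to treat $r,s\ge1$.

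In this case, the surviving generators are the entries of $\jmath b\imath$ from the first framing vector $e_1$ to the second framing vector $e_2$, for $b$ of bidegree $(r-1,s-1)$. Exchanging two adjacent letters changes $\jmath b\imath$ by a product of two shorter expressions of the same type, and these vanish on $M'$. So all surviving generators restrict to one function. It defines a proper equivariant map
$$\varphi:M'\to\mathbb A^1$$
to a line of weight $y$. The fiber $\Phi=\varphi^{-1}(1)$ is smooth and proper. Pushing forward to $\mathbb A^1$ shows that \eqref{partial} has at most a simple pole, and that
\begin{equation}\label{fiber}
(1-y^{-1})\,\chi(M,\mathcal F)\big|_{y=1}=\chi(\Phi,\mathcal F/\Lam\mathcal N^\vee).
\end{equation}

Let $B_1,B_2$ act on $\C[z_1,z_2]/(z_1^r,z_2^s)$ by multiplication. Put $\imath(e_1)=1$ and $\imath(e_2)=0$, and let $\jmath$ be $e_2$ times the coefficient of $z_1^{r-1}z_2^{s-1}$. These data are stable and costable. They define a $\mathsf T'$-fixed framed bundle $E_0$ with $c_2=rs$, $\V=xV_{r,s}$ and $\varphi=1$. Adding multiples of the origin to a point of the Uhlenbeck space changes none of the generators. Hence $\Phi$ is empty if $k<rs$. For $k\ge rs$, it consists of the invariant subsheaves of $E_0$ of colength $k-rs$ with quotient supported at the origin.

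On $\C^2$, the bundle $E_0$ is equivariantly trivial, and its fiber is $x'+x'^{-1}$ by \eqref{tangent} and \eqref{rect}. On the other hand, let $\Phi'\subset M(2,k-rs)$ be the fixed locus when the framing weights are $x'^{\pm1}$. As $x'^2=t_1^rt_2^{-s}$, all nonconstant generators vanish on $\Phi'$. So $\Phi'$ consists of the invariant subsheaves of the trivial bundle with quotient supported at the origin. The same reduced fixed locus in a punctual Quot scheme therefore maps bijectively onto $\Phi$ and onto $\Phi'$. Both are smooth, so $\Phi\cong\Phi'$.

Under this isomorphism $\V=\V'+xV_{r,s}$, where primes denote the classes on $\Phi'$. By \eqref{tangent} and \eqref{rect}, we have $\E=\E'$ and $\T=\T'+T_{r,s}$. Thus $\mathcal N=\mathcal N'+T_{r,s}-1$, and the right side of \eqref{fiber} equals
$$\frac{\hbar^{-rs}\,\sd(xV_{r,s})^m}{\Lam(T_{r,s}^\vee-1)}\,\chi\big(M(2,k-rs),\mathcal F'\big)(x').$$
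Since $\Lam(T_{r,s}^\vee-1)=-\hbar^{-2rs}\Lam(T_{r,s}-1)$, this is \eqref{zam}.
\end{proof}

\begin{corollary}\label{converse}
Every admissible series equals $\langle\g\rangle$ for some $\g\in\K[\E]((z))$.
\end{corollary}
\begin{proof}
By \eqref{zam}, the lowest coefficient of an admissible series has no poles away from $0$ and $\infty$. So it is a polynomial in $x+x^{-1}$. As $\langle\g\rangle=\g(x+x^{-1})+O(z)$ for $\g\in\K[\E]$, we can subtract a series $z^k\langle\g\rangle$ to remove this coefficient, and repeat.
\end{proof}

\subsection{Factorization}
The following proposition controls the denominators in $t_1$ and $t_2$.

\begin{proposition}\label{factor}
Let $\g\in A[\E][[v]]$ be a series without constant term. Then
$$\big\langle\Sym(\g/\varpi)\big\rangle=\Sym(F/\varpi)$$
for a series $F\in A((x))[[v,z]]$ with $F|_{z=0}=\g(x+x^{-1})$.
\end{proposition}
\begin{proof}
We use \cite[Lemma 5.3.4]{O}. Let $\mathcal F_j$ be equivariant $\Z/2$-graded sheaves on the symmetric powers of $\C^2$. Suppose they are factorizable: over disjoint pairs of cycles, they carry associative and commutative isomorphisms $\mathcal F_{i+j}\cong\mathcal F_i\boxtimes\mathcal F_j$. The lemma states that the generating series of the $\chi(\mathcal F_j)$ is then $\Sym\chi(\C^2,\mathcal G)$, where $\mathcal G$ is a series of equivariant K-theory classes. The coefficients of $P\cdot\chi(\C^2,\mathcal G)$ are Laurent polynomials.

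Divide \eqref{fixedsum} by the term with $\lambda=\mu=\varnothing$. The result is the localization formula for a series of Euler characteristics on the products $(\C^2)^{[i]}\times(\C^2)^{[j]}$. The factors $D_\lambda$ and $D_\mu$ come from determinants of tautological bundles. These are factorizable once they are placed in the parity of their ranks, which accounts for the sign in $\sd$.

The other factors are plethystic exponentials of integer combinations of the characters
$$(1-I_\lambda I_\mu^\vee)/P\qquad\text{and}\qquad(1-I_\lambda^{b}I_\mu^{b'})/P,$$
multiplied by monomials. By telescoping, each of these characters is a sum of terms $\hbar V_\mu^\vee$, $V_\lambda J$ or $V_\mu J$, where $J$ is a product of copies of $I_\lambda$, $I_\mu$ and $I_\mu^\vee$. Such a term comes from a dual tautological bundle or from a perfect complex $R\Gamma(\O_\Sigma\otimes\mathcal J)$. Here $\Sigma$ is one of the two universal subschemes, and $\mathcal J$ is a derived tensor product of universal ideal sheaves and their duals. These complexes split as direct sums under disjoint union, so their symmetric algebras are factorizable.

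Push forward to the symmetric powers of $\C^2$ and take cohomology sheaves. The lemma now applies, with the formal variables treated as additional gradings.
\end{proof}

\section{Preferred limits of toric partition functions}\label{limits}

\subsection{Strips}
Let $X$ be the toric Calabi-Yau threefold given by a regular unimodular triangulation of a lattice polygon, with the action of the full torus $T$. Assume that every triangle has a vertical side. The invariant curves dual to vertical sides are called \emph{preferred}. We take limits under the one-parameter subgroup $\sigma=(1,R)$ of $\ker\kappa$, where $R\gg0$ is chosen after the coefficient of the series. This is a preferred slope in the sense of \cite{NO,Ar}.

The triangles between two consecutive vertical lines form a \emph{strip}. Number them so that the curve joining the $i$th and $(i+1)$st fixed points is attracting at the $i$th. For $i<j$, let $u_{ij}$ be $u^\beta$ for the chain $\beta$ joining the $i$th and $j$th points. Let $\varsigma_i=1$ if the preferred direction is attracting at the $i$th point, and let $\varsigma_i=-1$ otherwise. This sign depends only on which side of the strip contains the vertical side of the triangle. Set
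$$c_{ij}=\begin{cases}-\hbar^{-\varsigma_i/2}&\text{if }\varsigma_i=\varsigma_j,\\ 1&\text{if }\varsigma_i\ne\varsigma_j.\end{cases}$$
For a compact preferred curve $\Gamma$, let $b_\Gamma$ be the degree of the attracting summand of its normal bundle.

\subsection{Evaluation of limits}
The following is the refined form of the strip formula of \cite{IKP}; compare \cite{Ta} and \cite[Sec.~5.3]{Ar}. We include the computation because the normalization matters.

\begin{proposition}\label{strip}
We have
$$Z(X)^\sigma=\sum_{\{\nu_\Gamma\}}\ \prod_\Gamma u^{|\nu_\Gamma|\Gamma}\,\hat a(T_{\nu_\Gamma})\,D_{\nu_\Gamma}^{\,b_\Gamma+1}\prod_{\rm strips}\ \prod_{i<j}\Sym\Big(\frac{c_{ij}\,u_{ij}\,I_{\nu_i}I_{\nu_j}^\vee}{\varpi}\Big).$$
The sum is over assignments of partitions to the compact preferred curves. The partition $\nu_i$ is the one on the preferred curve through the $i$th point, and is empty if that curve is not compact.
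\end{proposition}
\begin{proof}
By \cite{KLT}, the K-theoretic stable pair vertex equals the DT vertex divided by the DT vertex with empty legs. The limit of this quotient is computed in \cite[Sec.~8]{NO} and \cite[Sec.~4.3]{Ar}. Put $q=t_1$ and $t=t_2^{-1}$, with $(qt)^{1/2}=-Q$ and $(q/t)^{1/2}=\hbar^{1/2}$.

At a fixed point, write the partition $\nu$ on the preferred leg with its rows in the repelling direction. Write the partitions $\alpha_+$ and $\alpha_-$ on the attracting and repelling non-preferred legs with their rows in the preferred direction. The limit of the vertex is then
\begin{equation}\label{vertex}
\frac{t^{-\|\alpha_+^t\|^2/2}\,q^{-\|\alpha_-^t\|^2/2}}{\prod_{\square\in\nu}\big(1-q^{l(\square)+\frac{1-\varsigma}2}t^{a(\square)+\frac{1+\varsigma}2}\big)}\sum_\eta\hbar^{\varsigma|\eta|/2}\,s_{\alpha_+/\eta}\Big[\frac{t^{1/2}I_\nu}{1-t}\Big]s_{\alpha_-/\eta}\Big[\frac{q^{1/2}I_\nu^\vee}{1-q}\Big].
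\end{equation}
The two plethystic arguments are the alphabets denoted $t^{-\rho}q^{-\nu^t}$ and $q^{-\rho}t^{-\nu}$ in \cite{Ar}.

Apart from its power of $u$, an edge contributes $Q^\chi(-\kappa^{1/2})^{\rm ind}$. Here $\chi$ is the Euler characteristic of the thickened curve, and ind is the number of attracting minus the number of repelling deformation weights of the edge character. Let $\alpha$ be the partition $\alpha_+$ at the first endpoint of a non-preferred curve. Counting weights gives the following.
$$\begin{array}{c|c|c}
\text{curve}&\chi&{\rm ind}\\ \hline
\text{non-preferred, }\O(-1)^{\oplus2}&(\|\alpha^t\|^2+\|\alpha\|^2)/2&(\|\alpha^t\|^2-\|\alpha\|^2)/2\\
\text{non-preferred, }\O\oplus\O(-2)&\|\alpha^t\|^2&\varsigma|\alpha|\\
\text{preferred}&\|\nu\|^2+b_\Gamma\sum_\square(a-l)&\|\nu\|^2+b_\Gamma\sum_\square(a+l+1)
\end{array}$$

A preferred curve thus contributes $t^{\|\nu\|^2}D_\nu^{b_\Gamma}$. Together with the denominators of \eqref{vertex} at its two ends, this gives $\hat a(T_\nu)D_\nu^{b_\Gamma+1}$.

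In the first row, $\varsigma$ changes and $\alpha_-=\alpha^t$ at the second endpoint. In the second row, $\varsigma$ is unchanged and $\alpha_-=\alpha$. These edge terms cancel the monomials in \eqref{vertex}, leaving $(-1)^{|\alpha|}$ and $\hbar^{-\varsigma|\alpha|/2}$, respectively. We now sum over the non-preferred partitions with the skew Cauchy identities. This produces one factor for each pair $i<j$. The powers of $\hbar$ between the two points multiply to $\hbar^{-(\varsigma_i+\varsigma_j)/4}$, and the product of the two alphabets is $-I_{\nu_i}I_{\nu_j}^\vee/\varpi$. The formula follows.
\end{proof}

We also need one open version of this computation. Consider a strip of $L$ triangles with equal $\varsigma_i$ and empty $\nu_i$, and place a partition $\alpha$ on the free non-preferred leg at one end. Let $u_j$ be $u^\beta$ for the chain from that end to the $j$th point counted from that end, so that $u_1=1$. The Cauchy identity and the rule $\sum_\eta s_{\alpha/\eta}[\mathsf a]s_\eta[\mathsf b]=s_\alpha[\mathsf a+\mathsf b]$ show that inserting $\alpha$ multiplies the contribution of the strip by a monomial times
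\begin{equation}\label{open}
s_\alpha\Big[\frac{u_1+\dots+u_L}{1-q}\Big]\qquad\text{or}\qquad s_\alpha\Big[\frac{u_1+\dots+u_L}{1-t}\Big],
\end{equation}
depending on the end.

\section{Threefolds containing a Hirzebruch surface}\label{hirzebruch}

In this section, we prove Theorem \ref{engineering} and Corollary \ref{weyl}. By Corollary \ref{converse}, it suffices to show that $Z(X)/Z_f$, written in the variables \eqref{xv}, is admissible. We may assume that $S=\mathbb F_m$ with $m\ge0$. Since $f\cdot S=-2$ and $X$ has an ample divisor,
\begin{equation}\label{finite}
\text{each coset of $\Z f$ contains only finitely many effective $\beta$ with $\beta\cdot S\ge0$.}
\end{equation}

\subsection{A family of toric geometries}
Fix $L>m+1$. We define a triangulated polygon by describing its right half. The left half is the image of the right half under $(i,j)\mapsto(-i,j+mi)$. The lattice points of the right half are
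$$(0,j)\ \text{for}\ |j|\le L+m+1,\qquad(1,j)\ \text{for}\ |j|\le L,\qquad(2,0).$$
Assign them the heights
$$j^2,\qquad M+|j|+\varepsilon j^2,\qquad 4M,$$
respectively, where $M\gg0$ and $0<\varepsilon\ll1$. Use the same heights on the left half.

These heights induce a regular unimodular triangulation, whose right half is symmetric under $j\mapsto-j$. Above the horizontal axis, the strip $0\le i\le1$ consists of the triangle with vertices $(0,0),(1,0),(0,1)$, then $L$ triangles with apex $(0,1)$ and base on $i=1$, and then triangles with apex $(1,L)$ and base on $i=0$. All triangles in the strip $1\le i\le2$ have apex $(2,0)$.

Let $X^{(L)}$ be the resulting threefold. The divisor attached to the origin is $S$. We use the following properties.
\begin{enumerate}
\item[(a)] Every triangle has a vertical side, and every lattice point on the boundary is a vertex of the polygon. So $X^{(L)}$ resolves an isolated singularity, and its moduli spaces of stable pairs are proper.
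\item[(b)] Every triangle lies in a cone of the fan of $S$. So there is a toric retraction $\rho:X^{(L)}\to S$.
\item[(c)] The curves dual to the segments from $(0,1)$ to $(1,j)$, for $0\le j<L$, form a chain. Only its first curve meets $S$, and it does so transversally at a fixed point. The two symmetries give one such chain at each of the four fixed points of $S$. These $4L$ curves are contracted by $\rho$. Intersecting with the divisors attached to $(1,j+1)$ and its images shows that their classes are linearly independent.
\item[(d)] The heights with $\varepsilon=0$ give a nef divisor that vanishes on these $4L$ curves and on no other compact invariant curve.
\end{enumerate}
Call a nonnegative integer combination of the $4L$ curves a \emph{chain class}.

\begin{proposition}\label{toricadm}
The series $Z(X^{(L)})/Z_f$ is admissible.
\end{proposition}
\begin{proof}
By (a) and the rigidity theorem of \cite[Sec.~7]{NO}, the coefficients of $Z(X^{(L)})$ depend on $T$ only through $\kappa$. So $Z(X^{(L)})=Z(X^{(L)})^\sigma$, and Proposition \ref{strip} applies.

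The two invariant sections $B_1,B_2$ of $S$ are preferred. In each of the two adjacent strips, their endpoints are consecutive and are joined by a curve of class $f$. Let $B_1$ be the earlier one, and let $\lambda,\mu$ be the partitions on $B_1,B_2$. As only the parity of $m$ matters, we may use $m=B_1^2$ in \eqref{fixedsum}. Then
$$b_{B_1}=m,\qquad b_{B_2}=m-2,\qquad u^{B_1}=zx^{2+m},\qquad u^{B_2}=zx^{2-m}.$$
The signs $\varsigma$ of these endpoints are opposite in the two strips. So the factors involving only $\lambda$ and $\mu$ multiply to $Z_f$ times the summand of \eqref{fixedsum} with $\g=1$.

Let $i$ be another point in one of these strips. The chain from $i$ to the nearer section has intersection number one with $S$, so its variable has the form $x^{-1}v_i$. If $i$ comes before the sections, the factors pairing it with $\lambda$ and $\mu$ multiply to
$$\Sym\big(c_i\,x^{-1}v_i\,I_{\nu_i}(I_\lambda^\vee+x^2I_\mu^\vee)/\varpi\big)=\Sym\big(c_i\,v_i\,I_{\nu_i}\,\E^\vee/\varpi\big),$$
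where $c_i$ is the common value of the two constants $c_{ij}$. If $i$ comes after the sections, they multiply to $\Sym(c_iv_i\,\E I_{\nu_i}^\vee/\varpi)$.

All remaining factors involve classes orthogonal to $S$, and are independent of $x$, $\lambda$ and $\mu$. Thus $Z(X^{(L)})=Z_f\langle\g\rangle$, where $\g$ is a series in the variables $v^{\bar\Gamma}$ of the invariant curves $\Gamma\not\subset S$. By \eqref{finite}, the coefficient of each monomial in $v$ is a finite sum of descendents. Now apply Proposition \ref{poles}.
\end{proof}

\begin{proposition}\label{span}
Let $d\le L$. As $\beta$ ranges over the chain classes with $\beta\cdot S=d$, the classes $\mathsf X_\beta$ of $X^{(L)}$ span $H_T^*(S^{[d]})\otimes\K$.
\end{proposition}
\begin{proof}
We apply relative localization, as in \cite[Sec.~2]{MOOP}. A fixed relative pair consists of a fixed pair on $X^{(L)}$ transverse to $S$, and possibly a pair on an expansion along $S$. By (d), the first is supported on the four chains, and the class of the second is a multiple of the fiber over $S$. The two meet in a fixed point of $S^{[d]}$, given by a quadruple of partitions $\vec\alpha$. Hence
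$$\mathsf X_\beta=\sum_{\vec\alpha}O_{\beta,\vec\alpha}\,\Psi_{\vec\alpha}.$$
Here $O_{\beta,\vec\alpha}\in\K$ is the contribution of the unexpanded pairs, and $\Psi_{\vec\alpha}$ is the contribution of the expansions, which does not depend on $\beta$. A nontrivial expansion raises the Euler characteristic, so $\Psi_{\vec\alpha}=[\vec\alpha]+O(Q)$. The $\Psi_{\vec\alpha}$ therefore form a basis.

It remains to show that the series $\sum_\beta O_{\beta,\vec\alpha}u^\beta$ are linearly independent over $\K$. A minor with nonzero limit is nonzero, so it suffices to check this after taking the limit under $\sigma$. The limit is a product over the four chains. In each chain, the first curve contributes a monomial, and the rest is a strip of $L$ triangles as in \eqref{open}. Up to monomials and a common nonzero factor, we obtain the products of four Schur functions \eqref{open} in independent sets of variables. The variables of the four first curves record the sizes of the four partitions. Schur functions of a fixed degree at most $L$ remain linearly independent under the substitution \eqref{open}, which proves the claim.
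\end{proof}

\subsection{Proof of Theorem \ref{engineering}}
Set
$$\mathsf H_d=x^{-d}\,\mathsf Y_d/Z_f .$$
This is a power series in $z$ whose coefficients are Laurent series in $x$. For $\gamma=kB+k'f$, write $k(\gamma)=k$. By Proposition \ref{degen}, the part of $Z(X)/Z_f$ supported on a coset $\beta+H_2(S,\Z)$ is $v^{\bar\beta}$ times
\begin{equation}\label{coset}
\sum_{\gamma\in H_2(S,\Z)}z^{k(\gamma)}\big(\mathsf X_{\beta+\gamma},\mathsf H_{(\beta+\gamma)\cdot S}\big).
\end{equation}
The nef divisor in the hypothesis bounds $k(\gamma)$ from below. By \eqref{finite}, each value of $k(\gamma)$ occurs finitely often. The classes $\mathsf X_{\beta+\gamma}$ do not involve $x$. It therefore suffices to show that every $\mathsf H_d$ is admissible.

We first work with the three-dimensional torus $T$ acting on $Y$. Say that a power series in $z$ is \emph{$k$-admissible} if the conditions of Definition \ref{adm} hold for the coefficients of $z^j$ with $j\le k$. We show that $\mathsf H_d$ is $k$-admissible by induction on $k$, and for fixed $k$ by induction on $d$. There is nothing to prove for $k<0$.

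Apply \eqref{coset} to $X^{(L)}$ with $L\ge d$, and to a chain class $\beta$ with $\beta\cdot S=d$. The sum is admissible by Proposition \ref{toricadm}. If $\beta+\gamma$ is effective, then so is $\rho_*(\beta+\gamma)=\gamma$. The terms with $k(\gamma)>0$ are $k$-admissible by induction on $k$. If $k(\gamma)=0$ and $\gamma\ne0$, then $\gamma$ is a positive multiple of $f$, so that $(\beta+\gamma)\cdot S<d$. These terms are $k$-admissible by induction on $d$. Hence $(\mathsf X_\beta,\mathsf H_d)$ is $k$-admissible. By Proposition \ref{span} and the nondegeneracy of the pairing, so is $\mathsf H_d$.

Finally, return to a general $X$. Every torus in $\mathrm{Aut}(S)$ is conjugate into the standard one, and $N_{S/X}=\mathcal K_S\otimes\kappa$. So we may assume that $\mathbb T$ acts on $Y$ through a homomorphism $\mathbb T\to T$ compatible with $\kappa$. The moduli spaces of pairs on $Y/S$ are proper. Thus $\mathsf H_d$ is defined without localization and can be restricted to $\mathbb T$. We take its coordinates in a basis of the free module $H^*_T(S^{[d]})$.

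Admissibility says that
$$H_k\prod_{rs\le k}(1-x^2t_1^rt_2^s)(1-x^{-2}t_1^rt_2^s)$$
is a symmetric Laurent polynomial for each $k$, and that these polynomials satisfy the linear relations \eqref{zam}. The only denominators in these relations are $1-t_1^it_2^j$ with $(i,j)\ne(0,0)$. They remain nonzero on $\mathbb T$, since $\kappa$ is nontrivial. So the restriction of $\mathsf H_d$ is admissible. \qed

\section{Jacobi forms}\label{elliptic}

\subsection{The six geometries}\label{six}
Let $\mathbb B=\mathrm{Tot}\,\O_{\P^1}(-n)$, and let $\mathsf s$ be the fiber coordinate. Consider the following Weierstrass models, with $\mathsf x\in\mathcal K_{\mathbb B}^{-2}$ and $\mathsf y\in\mathcal K_{\mathbb B}^{-3}$.
$$\begin{array}{c|cccccc}
n&3&4&5&6&8&12\\ \hline
\mathsf y^2-\mathsf x^3&\mathsf s^2&\mathsf s^3&g\,\mathsf s^4&\mathsf s^4&\mathsf s^3\mathsf x&\mathsf s^5
\end{array}$$
Here $g\in H^0(\P^1,\O(2))$ has two simple zeros. In each case, $\C^\times$ acts over $\P^1$ by scaling $\mathsf s,\mathsf x,\mathsf y$ with positive weights. The form $d\mathsf s\,d\mathsf x/\mathsf y$ has nonzero weight. The model is projective over the cone obtained by contracting $C$, whose only fixed point is the vertex.

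For $n\ne5$, the model is a locally trivial family over $\P^1$ of elliptic surfaces with one du Val point. We let $X_n$ be its fiberwise minimal resolution.

For $n=5$, we use the crepant resolution of \cite{EJK}. Blow up successively the ideals $(\mathsf x,\mathsf y,\mathsf s)$, $(\mathsf y,e_1)$, $(\mathsf x,e_2)$ and $(e_2,e_3)$, where $e_i$ cuts out the $i$th exceptional divisor. The proper transform $X_5$ has equation
$$e_2(\mathsf y^2-g\,e_1^2\mathsf s^4)=e_1e_3^2e_4\mathsf x^3 .$$
It is smooth by the Jacobian criterion. The components of the preimage of $C$ are given by $\mathsf s=0$, by $e_1=e_2=0$, by $e_2=e_4=0$, and by the vanishing of $\mathsf y^2-ge_1^2\mathsf s^4$ together with $e_4$ or $e_3$. The first three are $\P^1$-bundles over $C$. The last two are $\P^1$-bundles over the rational double cover of $C$ branched along $g=0$.

In all cases, let $f_i$ be the ruling of $S_i$, and let $S_0$ be the component meeting the zero section. The classes $f_i$ and $-S_i$ pair as the simple roots and coroots of the untwisted affine root system of $\Delta$, with null root $\delta$. The simple reflections are
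$$s_i\beta=\beta+(\beta\cdot S_i)f_i .$$
A section $B_i$ of $S_i$ has degree $d_{f_i}$. The effective classes of degree zero are the nonnegative combinations of the $f_i$. The pullback of $C$ is $\sum a_i^\vee S_i$, with $a_i^\vee>0$ and $a_0^\vee=1$. Hence
\begin{equation}\label{level}
-\sum_ia_i^\vee\,\beta\cdot S_i=n\deg\beta .
\end{equation}

Adjacent surfaces share a curve of positive degree. So the curves on $S_1,\dots,S_p$ span a space of dimension $p+1$, and $\beta_0$ is well defined. The zero section meets $S_0$ in a curve of self-intersection $n-2>0$. The curve along which $S_0$ meets the other components is disjoint from it, and so is the negative section of $S_0$. Therefore the effective classes are generated by $f_0$ and the curves on $S_1,\dots,S_p$. In particular, $Z_k$ involves only nonnegative integer powers of $\q$.

The degree is given by a nef divisor, so Theorem \ref{engineering} applies to each $S_i$. Note that a series is $s_i$-invariant, coefficient by coefficient, exactly when its coefficients in the variables \eqref{xv} for $S_i$ are symmetric Laurent polynomials in $x$.

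\subsection{Degree zero and integrality}
Set
$$Z_{\rm root}=\Sym\Big(-\frac{1+\hbar^{-1}}P\sum_\gamma u^\gamma\Big),$$
where $\gamma$ ranges over the positive real affine roots.

\begin{proposition}\label{degzero}
We have $Z_{\rm fib}=c(\q)\,Z_{\rm root}$ for some $c(\q)\in1+\q\,\K[[\q]]$.
\end{proposition}
\begin{proof}
There are no curves of negative degree, so \eqref{zam} shows that $Z_{\rm fib}/Z_{f_i}$ is $s_i$-invariant. The same holds for $Z_{\rm root}/Z_{f_i}$, as $s_i$ permutes the positive roots other than $f_i$. So the support of $Z_{\rm fib}/Z_{\rm root}$ is an affine Weyl invariant set of effective classes of degree zero. Translation by a coroot $\xi$ sends such a class $\beta$ to $\beta-(\beta,\xi)\delta$. The whole orbit is effective only if $\beta\in\Z\delta$.
\end{proof}

As $\delta\cdot S_i=0$, dividing by $c(\q)$ preserves admissibility for each $S_i$. The next proposition is refined Gopakumar-Vafa integrality for $X_n$.

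\begin{proposition}\label{integral}
We have $Z(X_n)/c(\q)=\Sym(F/\varpi)$, where $F$ has coefficients in $A$.
\end{proposition}
\begin{proof}
The equation defines a series $F$ over $\K$. Let $F_k$ be its part of degree $k$. Then $F_0$ is defined over $A$ by Proposition \ref{degzero}. Assume that $F_0,\dots,F_{k-1}$ are defined over $A$. Fix $i$ and set $H=Z(X_n)/(c(\q)Z_{f_i})$. Its degree zero part $H^{(0)}=Z_{\rm root}/Z_{f_i}$ is an $s_i$-invariant unit.

We compare $H$ with the admissible series
$$H'=\big\langle\Sym(\g/\varpi)\big\rangle=\Sym(F'/\varpi)$$
of Proposition \ref{factor}. First choose $\g$ over $A$ so that $H$ and $H'$ agree in degree zero. Suppose they agree in degrees less than $j$, where $1\le j\le k$. By \eqref{zam}, the degree $j$ part of $H-H'$ has no poles, and so is $s_i$-invariant. This part equals $H^{(0)}(F_j-F_j')/\varpi$. Hence $F_j-F'_j$ is $s_i$-invariant. If $j<k$, its coefficients lie in $A[x+x^{-1}]$. Adding the corresponding polynomials in $\E$ to $\g$ makes $H$ and $H'$ agree in degree $j$ as well.

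On reaching $j=k$, we find that the coefficients of $u^\beta$ and $u^{s_i\beta}$ in $F_k$ are congruent modulo $A$. This holds for every $i$. Suppose some coefficient of $F_k$ is not in $A$, and choose such a class $\beta$ with the smallest intersection with an ample divisor. By \eqref{level}, $\beta\cdot S_i<0$ for some $i$. Then $s_i\beta$ is a smaller such class, a contradiction.
\end{proof}

If $j_1+j_2+\cdots\le k$, then $\prod_i(1-t^{j_i})$ divides $\prod_{j=1}^k(1-t^j)$. So Proposition \ref{integral} implies that the series
$$\phi_k=\mathsf D_kZ_k$$
has coefficients in $A\otimes\Q$.

\subsection{Theta functions}
As a function of $a$, the product $\mathsf D_k$ is a Weyl invariant theta function of index $\ell_k(a,a)/2$ for some $\ell_k$. We call $\ell_k$ its level. The long roots alone show that $\ell_k>nk$ for $k\ge1$. Let $\Theta_1,\Theta_2,\dots$ be the standard finite basis of theta functions of level $\ell_k-nk$ for the coroot lattice; see \cite[Ch.~13]{Kac}. For a sufficiently divisible integer $N$, set
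$$\mathcal R=\C[t_1^{\pm1/N},t_2^{\pm1/N}]((\q^{1/N})).$$

\begin{proposition}\label{theta}
For $k\ge1$, the series $\phi_k$ is Weyl invariant, and $\phi_k=\sum_jh_j\Theta_j$ for some $h_j\in\mathcal R$.
\end{proposition}
\begin{proof}
By \eqref{level}, the class $\beta_0/n$ pairs with the affine coroots as the basic fundamental weight. So a series $\phi$ in $\q$ and $e((\cdot,a))$ is a Weyl invariant formal theta function of level $\ell$ exactly when $u^{-\ell\beta_0/n}\phi$ is invariant under $s_0,\dots,s_p$.

Fix $i$ and use the variables \eqref{xv} for $S_i$. The coefficients of $u^{-\ell_k\beta_0/n}\mathsf D_k$ are symmetric Laurent polynomials in $x$. By the product formula for $\vartheta$, they vanish at $x^{\pm2}=t_1^rt_2^s$ whenever $d_{f_i}rs\le k$. By admissibility and the $s_i$-invariance of $Z_{\rm fib}/Z_{f_i}$, the coefficients of $u^{k\beta_0}Z_k$ are symmetric rational functions with at most simple poles at the same points. The product of these two series is therefore $s_i$-invariant.
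\end{proof}

\subsection{Residues}
We first identify $\beta_0$. The cubic identity in the following proof is the prepotential formula of \cite{IMS}. Let $\Delta_+$ be the set of positive roots of $\Delta$.

\begin{proposition}\label{cubic}
For $1\le i\le p$, we have
$$-\frac12\Big(K_{S_i}+\sum_{\gamma\in\Delta_+}(\gamma\cdot S_i)^2\,\gamma\Big)=d_{f_i}\,\beta_0 .$$
\end{proposition}
\begin{proof}
The left side has degree $d_{f_i}$ and lies in the span of the curves on $S_1,\dots,S_p$. We must show that it is orthogonal to $S_1,\dots,S_p$. By polarization, it suffices to show that the cubic form
$$\mathsf C(D)=D^3+\sum_{\gamma\in\Delta_+}(\gamma\cdot D)^3$$
vanishes on the span of these surfaces.

Let $1\le j\le p$ and $b=D\cdot f_j$, so that $s_jD=D+bS_j$. Write $D|_{S_j}=-\frac b2K_{S_j}+b'f_j$. Then
$$D^2S_j=2b^2+2bb',\qquad DS_j^2=-4b-2b',\qquad S_j^3=8.$$
So $(s_jD)^3=D^3+2b^3$. The sum over $\Delta_+$ changes by $-2b^3$. Thus $\mathsf C$ is Weyl invariant. Of our six root systems, only $A_2$ has an invariant cubic form, and that form is odd under the diagram automorphism. This automorphism is induced by the involution $\mathsf y\mapsto-\mathsf y$ of $X_3$, which preserves $\mathsf C$. So $\mathsf C=0$ in all cases.
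\end{proof}

\begin{proposition}\label{formal}
Equation \eqref{ellres} holds formally. That is, on the hyperplane \eqref{hyper},
\begin{equation}\label{system}
\phi_k(a)\cdot\mathsf D_{k-l}(a')\prod_{w\ne0}\vartheta(w)=\frac{\mathsf D_k(a)}{\vartheta(r\epsilon_1+s\epsilon_2-(\alpha,a))}\cdot\phi_{k-l}(a')
\end{equation}
as series in $\q$ with Laurent polynomial coefficients.
\end{proposition}
\begin{proof}
By Weyl invariance, we may assume that $\alpha=f_i$ with $i\ge1$. Use the variables \eqref{xv} for $S_i$, and set $m=B_i^2$. On the hyperplane, $x^2=t_1^rt_2^s$. Replacing $a$ by $a'$ replaces $x$ by $x'=xt_2^{-s}$ and fixes all variables $v$.

Write $U=T_{r,s}+U_++\hbar U_+^\vee$, where $U_+$ is the contribution of $\Delta_+\setminus\{\alpha\}$ to \eqref{Udef}. This set is a union of $\alpha$-strings with at most three elements. Let $\zeta$ be the midpoint of a string. By \eqref{rect}, a string with two elements contributes $u^\zeta xV_{r,s}$ to $U_+$, a string with three elements contributes $u^\zeta T_{r,s}$, and a string with one element contributes zero. Thus $U$ is a sum of exponentials $e(w)$, and exactly one $w$ is zero. We have
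\begin{equation}\label{norm}
(a,a)-(a',a')=2l\,\epsilon_1\epsilon_2,\qquad\sum_{\gamma\in\Delta}(\gamma,a)^2=2h^\vee(a,a).
\end{equation}
So the constant term in the Taylor expansion of \eqref{Udef} shows that the number of forms $w$ is $2h^\vee l$.

Now apply \eqref{zam} to the admissible series $H^{(0)}\cdot Z(X_n)/Z_{\rm fib}$, where $H^{(0)}=Z_{\rm root}/Z_{f_i}$. Using \eqref{flip} and $\hbar^{-1}U=U^\vee$, we compute
$$\frac{H^{(0)}(a')}{H^{(0)}(a)}=\Sym\Big((1+\hbar^{-1})\Big(U_++\sum_{j\ge1}\q^jU\Big)\Big)=\frac{\hat a(U_++\hbar U_+^\vee)}{\sd(U_+)\prod_{j\ge1}\Lam(\q^jU+\q^jU^\vee)} .$$
Also, $\hbar^{rs}/\Lam(T_{r,s}-1)=-\hat a(T_{r,s}-1)$. Hence $Z(X_n)/Z_{\rm fib}$ satisfies a recursion of the form \eqref{zam}, with total multiplier
\begin{equation}\label{multiplier}
-\frac{z^{rs}\,\sd(xV_{r,s})^m}{\sd(U_+)}\cdot\frac{\prod_{j\ge1}(1-\q^j)^{-4h^\vee l}}{\prod_{w\ne0}\vartheta(w)} .
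\end{equation}

Let $m'$ be the number of strings with two elements. Since $\sd(T_{r,s})=1$, the first fraction in \eqref{multiplier} is $u^{rs\beta}\sd(xV_{r,s})^{m-m'}$, where
$$\beta=B_i-\frac{m+2}2\,\alpha-\sum_{\text{two elements}}\zeta-4\sum_{\text{three elements}}\zeta .$$
As $K_{S_i}=-2B_i+(m-2)\alpha$, this class is the left side of Proposition \ref{cubic}. So $rs\beta=l\beta_0$. The class $\beta+\frac{m+m'}2\alpha$ is integral, and some coroot of $\Delta$ pairs with $\alpha$ to give $1$. Hence $m+m'$ is even, and the first fraction is exactly $u^{l\beta_0}$.

Finally, the ratio of $\vartheta(r\epsilon_1+s\epsilon_2-(\alpha,a))$ to $1-x^{-2}t_1^rt_2^s$ is $-1$ on the hyperplane. Comparing \eqref{multiplier} with Definition \ref{Zkdef} gives the claim.
\end{proof}

\begin{proposition}\label{anomaly}
On the hyperplane \eqref{hyper}, we have $\mathfrak m_k(a)=\mathfrak m_{k-l}(a')-\sum_ww^2$.
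\end{proposition}
\begin{proof}
For our six root systems, every quartic form invariant under $\mathrm{Aut}(\Delta)$ is a multiple of $(a,a)^2$. Evaluating at the highest root gives
$$\sum_{\gamma\in\Delta}(\gamma,a)^4=(h^\vee+6)(a,a)^2 .$$
Using \eqref{norm}, the quadratic term in the Taylor expansion of \eqref{Udef} yields
$$\sum_ww^2=\frac{h^\vee}3\,l\,(\epsilon_1^2+3\epsilon_1\epsilon_2+\epsilon_2^2)+\frac{h^\vee+6}3\,l\,\big((a,a)-l\epsilon_1\epsilon_2\big).$$
Since $h^\vee=3(n-2)$, another use of \eqref{norm} shows that this equals $\mathfrak m_{k-l}(a')-\mathfrak m_k(a)$.
\end{proof}

\subsection{Proof of Theorems \ref{jacobi} and \ref{recursion}}
We argue by induction on $k$, starting from $\phi_0=1$. Let $\mathcal R^{\rm an}\subset\mathcal R$ be the subring of series that converge absolutely for all $(\tau,\epsilon_1,\epsilon_2)$ with $\mathrm{Im}\,\tau>0$. Call such a point \emph{general} if
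$$i\epsilon_1+j\epsilon_2\notin\Z+\Z\tau\qquad\text{whenever}\qquad0<\max(|i|,|j|)\le2k.$$

Substitute $\phi_k=\sum h_j\Theta_j$ into \eqref{system}, for all $\alpha,r,s$ with $l\le k$. Write $a=a_0+\frac12(r\epsilon_1+s\epsilon_2)\alpha^\vee$ with $(\alpha,a_0)=0$, and take Fourier coefficients in $a_0$. We obtain a system of inhomogeneous linear equations for the $h_j$. By induction, all of its coefficients lie in $\mathcal R^{\rm an}$.

\subsubsection{Uniqueness}
Fix a general point, and let $\phi$ be a theta function of level $\ell_k-nk$ solving the homogeneous system. The factor multiplying $\phi_k$ in \eqref{system} does not vanish identically on the hyperplane. So $\phi$ vanishes on every hyperplane \eqref{hyper} with $l\le k$. Each root takes all integer values on the coroot lattice, so by quasi-periodicity $\phi$ vanishes on the entire zero divisor of $\mathsf D_k$. At a general point this divisor is reduced. Thus $\phi/\mathsf D_k$ is a holomorphic theta function of level $-nk<0$, and is zero.

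The system therefore has full column rank at every general point. This also proves the last assertion of Theorem \ref{recursion}.

\subsubsection{Convergence}
Given a general point, choose a maximal minor $E\in\mathcal R^{\rm an}$ that does not vanish there. By Cramer's rule, $Eh_j\in\mathcal R^{\rm an}$. So the $h_j$ define meromorphic functions, which are holomorphic at all general points and solve the system. Hence $\phi_k$ defines a meromorphic function, and \eqref{ellres} holds as an identity of functions.

\subsubsection{Transformation laws}
Let $SL_2(\Z)$ and the translations of $(\epsilon_1,\epsilon_2)$ by $(\Z+\Z\tau)^2$ act on functions with weight $2h^\vee k$ and index $\mathfrak m_k/2$. Any transform of $Z_k$ again has the form $\phi/\mathsf D_k$, where $\phi$ is a theta function of level $\ell_k-nk$ at each general point.

The group $SL_2(\Z)$ preserves each hyperplane \eqref{hyper}. So does a translation of $(\epsilon_1,\epsilon_2)$, once it is combined with a suitable lattice translation of $a$; the latter does not change the transform of $Z_k$. The forms $w$ and the map $a\mapsto a'$ are integral. By induction and Proposition \ref{anomaly}, the right side of \eqref{ellres} is a meromorphic Jacobi form on the hyperplane, of index $\mathfrak m_k/2$ and weight
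$$2h^\vee(k-l)+(2h^\vee l-1)=2h^\vee k-1.$$
So every transform of $Z_k$ also satisfies \eqref{ellres}. By uniqueness, it equals $Z_k$.

\subsubsection{Holomorphy}
The poles of $\phi_k$ can lie only on divisors $i\epsilon_1+j\epsilon_2=b\tau+b'$, with $i,j$ coprime and $b,b'\in\Q$. By modularity, it suffices to exclude those with $b=0$. The order of vanishing of an element of $\mathcal R^{\rm an}$ along such a divisor is the minimum of the orders of its coefficients in $\q$. The coefficients of $h_j$ are Laurent polynomials by Proposition \ref{theta}. So $Eh_j$ vanishes to at least the same order as $E$, and $h_j$ has no pole.

Thus $\phi_k$ is holomorphic. For generic $(\epsilon_1,\epsilon_2)$ and small $\q$, the quotient $(Eh_j)/E$ expands to the series $h_j$. So the Fourier expansion of $\phi_k$ is the series $\mathsf D_kZ_k$. This series is Weyl invariant by Proposition \ref{theta}, and it involves no negative powers of $\q$ by Section \ref{six}. \qed

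\begin{thebibliography}{DGHKKL}

\bibitem[Ar]{Ar} N. Arbesfeld, \emph{K-theoretic Donaldson-Thomas theory and the Hilbert scheme of points on a surface}, arXiv:1905.04567.

\bibitem[BM]{BM} T.-H. Buelles and M. Moreira, \emph{Weyl symmetry for curve counting invariants via spherical twists}, arXiv:2108.06751.

\bibitem[DGHKKL]{DGHKKL} M. Del Zotto, J. Gu, M.-x. Huang, A.-K. Kashani-Poor, A. Klemm and G. Lockhart, \emph{Topological strings on singular elliptic Calabi-Yau 3-folds and minimal 6d SCFTs}, JHEP 03 (2018), 156.

\bibitem[DL]{DL} M. Del Zotto and G. Lockhart, \emph{On exceptional instanton strings}, arXiv:1609.00310.

\bibitem[EJK]{EJK} M. Esole, P. Jefferson and M. J. Kang, \emph{The geometry of $F_4$-models}, arXiv:1704.08251.

\bibitem[FG]{FG} B. Fantechi and L. G\"ottsche, \emph{Riemann-Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. 14 (2010).

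\bibitem[FL]{FL} V. Fateev and A. Litvinov, \emph{On AGT conjecture}, JHEP 02 (2010), 014.

\bibitem[GKSW]{GKSW} J. Gu, A. Klemm, K. Sun and X. Wang, \emph{Elliptic blowup equations for 6d SCFTs. II: Exceptional cases}, arXiv:1905.00864.

\bibitem[HKLV]{HKLV} B. Haghighat, A. Klemm, G. Lockhart and C. Vafa, \emph{Strings of minimal 6d SCFTs}, Fortsch. Phys. 63 (2015).

\bibitem[HS]{HS} D. Holmes and Y. Schuler, \emph{Experiments with membranes, maps and sheaves}, arXiv:2609.03152.

\bibitem[HKK]{HKK} M.-x. Huang, S. Katz and A. Klemm, \emph{Topological string on elliptic CY 3-folds and the ring of Jacobi forms}, JHEP 10 (2015), 125.

\bibitem[IMS]{IMS} K. Intriligator, D. Morrison and N. Seiberg, \emph{Five-dimensional supersymmetric gauge theories and degenerations of Calabi-Yau spaces}, Nuclear Phys. B 497 (1997).

\bibitem[IKP]{IKP} A. Iqbal and A.-K. Kashani-Poor, \emph{The vertex on a strip}, Adv. Theor. Math. Phys. 10 (2006).

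\bibitem[IKV]{IKV} A. Iqbal, C. Koz\c{c}az and C. Vafa, \emph{The refined topological vertex}, JHEP 10 (2009), 069.

\bibitem[Kac]{Kac} V. Kac, \emph{Infinite-dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[KKV]{KKV} S. Katz, A. Klemm and C. Vafa, \emph{Geometric engineering of quantum field theories}, Nuclear Phys. B 497 (1997).

\bibitem[KLP]{KLP} J. Kim, K. Lee and J. Park, \emph{On elliptic genera of 6d string theories}, arXiv:1801.01631.

\bibitem[KLT]{KLT} N. Kuhn, H. Liu and F. Thimm, \emph{The 3-fold K-theoretic DT/PT vertex correspondence holds}, arXiv:2311.15697.

\bibitem[LW]{LW} J. Li and B. Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).

\bibitem[MOOP]{MOOP} D. Maulik, A. Oblomkov, A. Okounkov and R. Pandharipande, \emph{Gromov-Witten/Donaldson-Thomas correspondence for toric 3-folds}, Invent. Math. 186 (2011).

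\bibitem[MPT]{MPT} D. Maulik, R. Pandharipande and R. Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. 3 (2010).

\bibitem[NY]{NY} H. Nakajima and K. Yoshioka, \emph{Instanton counting on blowup. I}, Invent. Math. 162 (2005).

\bibitem[NO]{NO} N. Nekrasov and A. Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. 3 (2016).

\bibitem[OS]{OS} G. Oberdieck and J. Shen, \emph{Curve counting on elliptic Calabi-Yau threefolds via derived categories}, J. Eur. Math. Soc. 22 (2020).

\bibitem[O]{O} A. Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem[Po]{Po} R. Poghossian, \emph{Recursion relations in CFT and $N=2$ SYM theory}, JHEP 12 (2009), 038.

\bibitem[SB]{SB} E. Sysoeva and A. Bykov, \emph{Recurrence relation for instanton partition function in $SU(N)$ gauge theory}, arXiv:2209.14949.

\bibitem[Ta]{Ta} M. Taki, \emph{Refined topological vertex and instanton counting}, JHEP 03 (2008), 048.

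\bibitem[Y]{Y} S. Yanagida, \emph{Five-dimensional $SU(2)$ AGT conjecture and recursive formula of deformed Gaiotto state}, arXiv:1005.0216.

\bibitem[Z]{Z} Al. Zamolodchikov, \emph{Conformal symmetry in two dimensions: an explicit recurrence formula for the conformal partial wave amplitude}, Comm. Math. Phys. 96 (1984).

\end{thebibliography}

\end{document}
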